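\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}{Theorem}[section]
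\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A converse to the Gross--Zagier CM value formulas and a presentation of the class group of $\Q(j)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G15; 11G18; 11R29; 11F33; 11F80}
\keywords{Gross--Zagier CM value formula; Hauptmodul; ideal class group; modular forms of weight one}

\begin{abstract}
Let $j$ be a singular modulus of prime discriminant. In this work, we prove that the factorizations of the CM values of differences of Hauptmoduls, together with their analogues on the curves $X_0(M)$ of positive genus, give all the relations among the supersingular primes in the ideal class group of $\Q(j)$. This yields a presentation of that group, with no prime inverted, in terms of representation numbers of binary quadratic forms.
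\end{abstract}

\maketitle

\section{Introduction}

In their celebrated work \cite{GZ85}, Gross and Zagier factor the difference of two singular moduli, and in \cite{GZ86} they carry the computation over to Heegner points on $X_0(N)$. Since Borcherds' work \cite{Bor}, such formulas have been viewed as statements about CM values of modular functions with special divisors. Many have been found, for example by Schofer \cite{Sch}, Ehlen \cite{Eh1}, and Yang and Yin \cite{YY}. In particular, Ye \cite{Ye} shows that $\pi_N(z_1)-\pi_N(z_2)$ is a Borcherds lift whenever $\pi_N$ is a Hauptmodul for $\Gamma_0(N)$, and factors products of its CM values for $N\in\{3,5,7,13\}$.

A formula of this kind for an individual CM value says that an explicit product of primes of supersingular reduction is a principal ideal. It is therefore a relation in a class group, as is Stickelberger's factorization of a Gauss sum. This raises the converse question: does every relation among the supersingular primes follow from formulas of Gross--Zagier type? We show that the answer is yes for the field generated by a singular modulus of prime discriminant.

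Throughout, $D>3$ is a prime with $D\equiv3\pmod 4$. Let $K=\Q(\sqrt{-D})$, with ring of integers $\OO$, different $\fd=\sqrt{-D}\,\OO$ and quadratic character $\chi$. Put
$$
F=\Q(j(\OO)),\qquad H=K(j(\OO)),\qquad G=\Gal(H/K).
$$
We identify $G$ with $\Cl(K)$ by the Artin map. Its order $h$ is odd, so every element has a unique square root. Complex conjugation $c$ generates $\Gal(H/F)$ and inverts $G$.

Call a prime of $F$ or $H$ \emph{supersingular} if it lies over a rational prime $p$ that does not split in $K$. The primes of $H$ over such a $p$ are permuted simply transitively by $G$. Exactly one of them is fixed by $c$, and we denote it by $\fP_p$. We write ideals additively, as divisors. The group $\cI$ of divisors of $H$ with supersingular support is the free $\Z[G]$-module on the $\fP_p$. Its subgroup $\cI^+$ of $c$-invariant divisors is the free $\Lambda$-module on the $\fP_p$, where $\Lambda\subset\Z[G]$ is the subring fixed by $\sigma\mapsto\sigma^{-1}$. The divisors of $F$ with supersingular support form the subgroup $\cI_F\subset\cI^+$, of index $2$, in which $\fP_D$ has even multiplicity.

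For $n\geq1$ define, summing over integral ideals $\fc$ of $K$,
\begin{equation}\label{Zdef}
\Theta(n)=\sum_{\Nm\fc=n}[\fc]^{1/2}\in\Lambda,\qquad
Z(n)=\sum_{\substack{p\mid n\\ \chi(p)\neq1}}\nu_p(n)\,\Theta(n/p)\,\fP_p\in\cI^+ .
\end{equation}
Here $\nu_D(n)=\ord_Dn$, and $\nu_p(n)=\frac12(1+\ord_pn)$ for inert $p$, which is an integer whenever $\Theta(n/p)\neq0$. Up to normalization, $Z(n)$ is the special cycle of Kudla, Rapoport and Yang \cite{KRY}. For $\cA\in G$ and $n\geq1$, let $R_\cA(n)$ be the number of integral ideals of norm $n$ in $\cA$, multiplied by $2$ if $D\mid n$. Put $R_\cA(0)=1$ and
\begin{equation}\label{Deltadef}
\Delta_{M,\cA}(m)=\sum_{0\leq n<mD/M}R_\cA(n)\,Z(mD-nM).
\end{equation}

Next we describe the modular functions. Let $M>1$ be a power of a prime $N$ that splits in $K$. A \emph{Hecke relation} of level $M$ is a finite formal sum $T=\sum_{N\nmid m}e_mT_m$, with $e_m\in\Z$, that annihilates $S_2(\Gamma_0(M))$. For $y\in Y_0(M)$, the divisor $T(y-\infty)$ is then principal. Let $\Psi_T(\,\cdot\,,y)$ be the function on $X_0(M)$ with this divisor whose $q$-expansion has leading coefficient $1$. When $X_0(M)$ has genus zero, $T_1$ is a Hecke relation and
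$$
\Psi_{T_1}(z_1,z_2)=\pi_M(z_1)-\pi_M(z_2).
$$
Write $M\OO=\fm\bar\fm$ with $\fm$ and $\bar\fm$ coprime. The Heegner points of orientation $\fm$ are the points $(\C/\fa,\ \fm^{-1}\fa/\fa)\in X_0(M)(H)$. If $x$ and $y$ have orientations $\fm$ and $\bar\fm$, we call $\Psi_T(x,y)$ a \emph{Gross--Zagier number}. Since $h$ is odd, every such pair is $G$-conjugate to a pair $(x,\bar x)$. So the following formula factors all Gross--Zagier numbers.

\begin{Theorem}\label{formula}
Let $T=\sum e_mT_m$ be a Hecke relation of level $M$, let $x=(\C/\fa,\ \fm^{-1}\fa/\fa)$, and let $\cA$ be the class of $\fa\bar\fa^{-1}\bar\fm$. Then $\Psi_T(x,\bar x)\in H^\times$, and
\begin{equation}\label{GZrel}
\dv\Psi_T(x,\bar x)=\sum_me_m\,\Delta_{M,\cA}(m).
\end{equation}
\end{Theorem}

\begin{Remark}
Theorem \ref{formula} is a variant of the computation in \cite[Ch.~III]{GZ86} and is proved by the same method. Taking opposite orientations removes the self-intersections and the contributions above $N$. Every class $\cA$ occurs as $\fa$ varies.
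\end{Remark}

Let $\cR\subset\cI^+$ be the $\Lambda$-module generated by the divisors \eqref{GZrel}, for all $M$, $T$ and $\cA$. We can now state the main result.

\begin{Theorem}\label{main}
A divisor $\fb\in\cI_F$ is principal in $F$ if and only if $\fb\in\cR$. Moreover, every ideal class of $F$ meets $\cI_F$, so that
$$
\Cl(F)\cong\cI_F/(\cR\cap\cI_F).
$$
\end{Theorem}

The right hand side is defined using only binary quadratic forms of discriminant $-D$ and Hecke operators in weight $2$. The theorem has the following consequences.

\begin{Corollary}\label{cor1}
Every element of $F^\times$ whose divisor has supersingular support is a unit of $H$ times a product of Gross--Zagier numbers and their inverses.
\end{Corollary}

\begin{Corollary}\label{cor2}
The natural map $\cI/(\Z[G]\cR+\Z\dv\sqrt{-D})\to\Cl(H)$ becomes an isomorphism after inverting $h$.
\end{Corollary}

The proof also gives an unconditional polynomial bound for generators, whereas Minkowski's bound for $F$ is exponential in $h$.

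\begin{Corollary}\label{cor3}
There is an absolute constant $C$ such that $\Cl(F)$ is generated by the supersingular primes over $p\leq CD^6$.
\end{Corollary}

We illustrate the relations with two Hauptmoduls.

\begin{Example}
Let $D=7$, $M=2$ and $\pi_2=\eta(\tau)^{24}/\eta(2\tau)^{24}$. The values of $\pi_2$ at the two Heegner points are $(-47\pm45\sqrt{-7})/2$. Their difference is $\pm3^2\cdot5\sqrt{-7}$, in agreement with
$$
\Delta_{2,1}(1)=Z(7)+Z(5)+2Z(3).
$$
\end{Example}

\begin{Example}
Let $D=283$. Then $h=3$, and $F$ is the cubic field of discriminant $-283$, which has class number $2$. For $M=7$ and $\cA=1$, the divisor of $\pi_7(x)-\pi_7(\bar x)$ is
$$
\sum_{i=0}^{6}Z(283-7i^2)=\dv(15)+\fP_3-\fP_5+\fP_{19}+\fP_{31}+\fP_{283}.
$$
\end{Example}

\begin{Remark}
The idea of the proof is that $\sum(\Theta(n)+\eps Z(n))q^n$, with $\eps^2=0$, is formally a Hecke eigenform of weight one. We show that the relations $\cR$ alone force it to be $\ell$-adically modular, once one Euler factor is removed. The trace of the associated Galois representation then inverts the Artin map of $F$.

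Several ingredients come from earlier work. The link between the cycles $Z(n)$ and forms of weight one is due to Kudla, Rapoport and Yang \cite{KRY}, Duke and Li \cite{DL}, and Ehlen \cite{Eh2}. Darmon, Lauder and Rotger \cite{DLR} express the coefficients of first order $p$-adic deformations of theta series through class field theory. For odd non-Eisenstein primes, Calegari and Geraghty \cite{CG} identify minimal deformations unramified at $\ell$ with torsion forms of weight one. Our argument for unramifiedness at $\ell$ is the doubling argument in the form given by Calegari and Specter \cite{CS}. The plan of inverting an explicit map by means of a modular Galois representation is modelled on Sharifi's conjecture \cite{Sha}. To our knowledge, the completeness of the relations has not been proved before.
\end{Remark}

\begin{Remark}
We treat only prime discriminants, as in the algebraic part of \cite{GZ85} and in \cite{KRY,DL}. The proof uses curves of positive genus, and we do not know whether Hauptmoduls alone suffice. We also do not claim that the Gross--Zagier numbers generate all units.
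\end{Remark}

The paper has two parts. In the first, we review the reductions of Heegner points in Section~\ref{review} and prove Theorem~\ref{formula} in Section~\ref{pfformula}. In the second, we establish modularity in Section~\ref{prelim} and invert the Artin map in Section~\ref{galois}. Theorem~\ref{main} and its corollaries are proved in Section~\ref{pfmain}.

\part{A Gross--Zagier Type CM Value Formula}

\section{Review of Reductions of Heegner Points}\label{review}

Fix a prime $\fP$ of $H$ over $p$. Let $W$ be the completed maximal unramified extension of the ring of integers of $H_\fP$, and let $\varpi$ be a uniformizer. There is an elliptic curve $E/W$ with CM by $\OO$ and invariant $j(\OO)$. The curve $E_\fa=\fa\otimes_\OO E$ is a model of $\C/\fa$.

\subsection{Homomorphisms of CM Elliptic Curves}
If $p$ splits in $K$, these curves are ordinary, and every homomorphism between their reductions is $\OO$-linear.

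Suppose that $p$ does not split. Then $\OO_E=\End(E\bmod\varpi)$ is a maximal order in a quaternion algebra $K\oplus V$, where $V$ consists of the conjugate-linear elements. Put $\cL=\OO_E\cap V$, and write $\Nm$ for the reduced norm. The following facts are due to Gross and Zagier; see \cite[\S3]{GZ85}, \cite[Ch.~III, \S\S7, 9]{GZ86} and \cite[\S5]{KRY}. Part (3) is Gross's theorem on canonical liftings \cite{Gr}.

\begin{Proposition}\label{quat}
Let $\fP=\sigma\fP_p$ with $\sigma\in G$.
\begin{enumerate}
\item If $p$ is inert, then $\OO_E\subset\fd^{-1}\oplus\fd^{-1}\cL$ is the preimage of the graph of an isomorphism $\fd^{-1}/\OO\to\fd^{-1}\cL/\cL$. If $p=D$, then $\OO_E=\OO\oplus\cL$.
\item The $\OO$-module $\cL$ is isomorphic to an ideal $\fc$ of class $\sigma^{\pm2}$. The reduced norm corresponds to $p\Nm(\cdot)/\Nm\fc$ if $p$ is inert, and to $\Nm(\cdot)/\Nm\fc$ if $p=D$.
\item An element $\alpha+\beta\in\OO_E$ with $\alpha\in K$ and $0\neq\beta\in V$ lifts to $W/\varpi^i$ if and only if $i\leq\nu_p(D\Nm\beta)$.
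\end{enumerate}
\end{Proposition}

The sign in (2) will not matter, since $\Theta(n)$ is invariant under inversion. The class of $\cL$ is trivial at $\fP_p$ because $c$ fixes $\fP_p$ and inverts this class.

\subsection{Valuations as Intersection Numbers}
Let $x,y$ be Heegner points of orientations $\fm,\bar\fm$. An $\OO$-linear isogeny of degree prime to $N$ preserves orientations. Hence $x$ is not in the support of $T_my$ when $N\nmid m$, and $\Psi_T(x,y)\in H^\times$.

\begin{Lemma}\label{inter}
If $p=N$, then $\ord_\fP\Psi_T(x,y)=0$. If $p\neq N$, then
$$
\ord_\fP\Psi_T(x,y)=\frac12\sum_me_m\sum_b\max\{i:\ b\text{ lifts to }W/\varpi^i\},
$$
where $b$ runs over the isogenies of degree $m$ from $y\bmod\varpi$ to $x\bmod\varpi$ that respect the level structures.
\end{Lemma}

\begin{proof}
Consider $u=\Psi_T(\,\cdot\,,y)$ on the standard model of $X_0(M)$ over $W$. The points of $T_my$ have integral $j$-invariant, so their closures miss the cusps. Near the reduction of $\infty$ we thus have $u=\varpi^eq^{e'}u_0$ with $u_0\in W[[q]]^\times$. The normalization of $u$ gives $e=0$. So the component of the special fibre through $\infty$ does not occur in $\dv u$.

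Let $p=N$. The special fibre has two outer components, which are reduced. At their ordinary points the model is smooth, and the level subgroup is connected on the component through $\infty$ and \'etale on the other \cite[Ch.~III, \S\S1, 3]{GZ86}. The point $x$ reduces to an ordinary point of one of them, and all points of $T_my$ reduce to ordinary points of the other. So the horizontal part of $\dv u$ misses $x$. If $x$ meets the component through $\infty$, we are done. Otherwise $T(y-\infty)$ has degree zero on every component of a desingularization. The vertical part of $\dv u$ is then a multiple of the whole fibre, and hence is zero.

Let $p\neq N$. The model is smooth with connected fibres, so $\ord_\fP u(x)=\sum e_m\,(x\cdot T_my)$. Let $W[[s]]$ be the universal deformation ring of $x\bmod\varpi$. For each $b$, let $\mathcal Z_b\subset\operatorname{Spec}W[[s]]$ be the closed subscheme over which $b$ lifts to an isogeny with source $y$. The scheme of subgroups of order $m$ of an elliptic curve is finite and flat \cite[Theorem 6.8.1]{KM}. Therefore $\mathcal Z_b$ is finite and flat over $W$, and is a horizontal divisor.

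The pullback of $T_my$ to $\operatorname{Spec}W[[s]]$ is also horizontal. The points of $T_my$ have automorphism group $\{\pm1\}$, so this pullback agrees with $\frac12\sum_b\mathcal Z_b$ on the generic fibre, and hence everywhere. Intersecting with the section $x$ gives the formula.
\end{proof}

\section{Proof of Theorem \ref{formula}}\label{pfformula}

By Lemma \ref{inter}, primes that split in $K$ do not contribute. Let $\fP=\sigma\fP_p$ be supersingular, and choose $\fa$ in its class to be prime to $pND$. The homomorphisms $E_{\bar\fa}\to E_\fa$ modulo $\varpi$ form the lattice $\fa\OO_E\bar\fa^{-1}$, and the degree is the reduced norm. Note that $\fa\cL\bar\fa^{-1}=\cL$, because $\cL$ is conjugate-linear.

Write such a homomorphism as $b=\alpha+\beta$. The part $\beta$ always carries the $\bar\fm$-torsion into the $\fm$-torsion. So $b$ respects the level structures exactly when $\alpha$ kills the $\bar\fm$-torsion. The isogenies to be counted therefore satisfy
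$$
\alpha\in\fd^{-1}\bar\fm\fa\bar\fa^{-1},\quad \beta\in\fd^{-1}\cL,\quad D\Nm\alpha=nM,\quad D\Nm\beta=n',\quad nM+n'=mD.
$$
Here $n'>0$, since $N\nmid mD$. By Proposition \ref{quat}(3), each has multiplicity $\nu_p(n')$. Let $\vartheta$ be the coefficient of $\sigma$ in $\Theta(n'/p)$, taken to be $0$ if $p\nmid n'$.

Suppose that $p$ is inert. By Proposition \ref{quat}(2), there are $2\vartheta$ choices of $\beta$. If $D\mid n$, there are $R_\cA(n)$ choices of $\alpha$. Both $\alpha$ and $\beta$ are integral at $D$, so every pair occurs. If $D\nmid n$, there are $2R_\cA(n)$ choices of $\alpha$. Since $\Nm\alpha+\Nm\beta\in\Z$, the class of $\beta$ in the group $\fd^{-1}\cL/\cL$ of order $D$ is plus or minus the nonzero class glued to $\alpha$. So exactly half of the pairs occur. In both cases there are $2R_\cA(n)\vartheta$ isogenies.

Suppose that $p=D$. Then $\alpha$ and $\beta$ must be integral at $D$. The count is again $2R_\cA(n)\vartheta$, which is zero unless $D\mid n$.

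Lemma \ref{inter} now shows that $\ord_\fP\Psi_T(x,\bar x)$ is the coefficient of $\sigma\fP_p$ on the right hand side of \eqref{GZrel}. \qed

\part{The Converse Theorem}

\section{Preliminary Results}\label{prelim}

Put $\cC=\cI^+/\cR$. In this section we show that the generating series of the $Z(n)$, with coefficients in $\cC$, is $\ell$-adically modular. We need only the relations with $\cA=1$, and we drop $\cA$ from the notation.

\begin{Lemma}\label{fg}
Choose a prime in each nonzero square class modulo $D$, and let $N_0$ be the largest of these $(D-1)/2$ primes. Then $\cC$ is generated over $\Lambda$ by the $\fP_p$ with $p\leq DN_0$. In particular, $\cC$ is a finitely generated abelian group.
\end{Lemma}

\begin{proof}
Let $p>DN_0$ be inert. Then $-p$ is a square modulo $D$, so one of the chosen primes $N$ satisfies $p+N=mD$ with $m\in\Z$. This $N$ splits in $K$, and we have $N\nmid m$ and $m<p$. In
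$$
\Delta_N(m)=Z(mD)+Z(p)+\sum_{n\geq2}R(n)Z(mD-nN)
$$
we have $Z(p)=\fP_p$, and all other terms are supported over primes smaller than $p$.

By Sturm's bound, $T_m$ acts on $S_2(\Gamma_0(N))$ as an integral combination of the $T_{m'}$ with $m'\leq(N+1)/6$; see \cite[Theorem 9.23]{St}. So in $\cC$ the divisor $\Delta_N(m)$ equals a combination of the $\Delta_N(m')$. These are supported over primes at most $DN<p$. The lemma follows by induction on $p$.
\end{proof}

Let $A=\Lambda\oplus\eps\cC$, a commutative ring with $\eps^2=0$, and put $a(n)=\Theta(n)+\eps Z(n)\in A$.

\begin{Lemma}\label{euler}
As formal Dirichlet series,
$$
\sum_{n\geq1}a(n)n^{-s}=\prod_p\bigl(1-a(p)p^{-s}+\chi(p)p^{-2s}\bigr)^{-1}.
$$
Here $a(p)=\Theta(p)$ for split $p$, $a(p)=\eps\fP_p$ for inert $p$, and $a(D)=1+\eps\fP_D$.
\end{Lemma}

\begin{proof}
Modulo $\eps$, this is the Euler product of the character $\fc\mapsto[\fc]^{1/2}$. With $X=p^{-s}$, the factors at an inert prime and at $D$ are
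$$
\frac1{1-X^2}+\eps\fP_p\sum_{i\geq1}iX^{2i-1}\qquad\text{and}\qquad\frac1{1-X}+\eps\fP_D\sum_{i\geq1}iX^i .
$$
Multiplying out gives \eqref{Zdef}.
\end{proof}

Now fix any prime power $\ell^k$ and put $B=A/\ell^kA$. This is a finite ring by Lemma \ref{fg}. Choose a prime $N\equiv1\pmod D$ with $N\neq\ell$, and set
$$
f=\sum_{N\nmid n}a(n)q^n\in B[[q]],\qquad L=DN^{(D+5)/2}.
$$

\begin{Lemma}\label{mero}
Let $z:B\to\Z/\ell^k$ be additive. There are holomorphic modular forms $Q\in M_{w_0}(\Gamma_0(L))$ and $P\in M_{w_0+1}(\Gamma_0(L),\chi)$, for some $w_0$, with integral $q$-expansions, such that
$$
Q\not\equiv0\pmod\ell\qquad\text{and}\qquad Q\cdot z(f)\equiv P\pmod{\ell^k}.
$$
\end{Lemma}

\begin{proof}
For $0\leq\mu\leq(D-1)/2$ put
$$
\theta_\mu(\tau)=\sum_{\substack{\alpha\in\OO\\ \alpha\equiv\mu\ (\fd)}}q^{\Nm\alpha/D}=\sum_{n\equiv\mu^2\ (D)}R(n)q^{n/D},\qquad
\varphi_\mu=\sum_{\substack{n\equiv-\mu^2\ (D)\\ N\nmid n}}z(\eps Z(n))q^{n/D}.
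$$
Since $N\equiv1\pmod D$, the definition \eqref{Deltadef} gives, for $1\leq i\leq(D+1)/2$,
\begin{equation}\label{system}
\sum_\mu\theta_\mu(N^i\tau)\,\varphi_\mu=\sum_{N\nmid m}z\bigl(\eps\Delta_{N^i}(m)\bigr)q^m .
\end{equation}

We first show that the right hand side is modular. By the definition of $\cR$, the rule $T_m\mapsto z(\eps\Delta_{N^i}(m))$ is well defined on the $\Z$-span of the $T_m$, $N\nmid m$, in $\End S_2(\Gamma_0(N^i))$. This span is free, so the rule lifts to a map to $\Z$. Extend the lift to a $\Q$-linear functional on the full rational Hecke algebra. It corresponds to a cusp form, from which we remove the coefficients of index divisible by $N$. The result is a form $g_i\in S_2(\Gamma_0(N^{i+2}))$ with integral coefficients that reduces to the right hand side of \eqref{system}.

Let $Q_0$ be the determinant of the square matrix $(\theta_\mu(N^i\tau))_{i,\mu}$. Let $P_0$ be the determinant obtained on replacing the column $\mu=0$ by $(g_i)_i$. Cramer's rule gives
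$$
Q_0\,\varphi_0\equiv P_0\pmod{\ell^k}.
$$

Next we show that $Q_0\not\equiv0\pmod\ell$. Each $\theta_\mu$ has a coefficient equal to $1$. For $\mu=0$ it is the constant term. Otherwise it is the coefficient of $q^{p^2/D}$ for an inert prime $p\equiv\pm\mu\pmod D$. So $\theta_\mu\bmod\ell$ has a finite order of vanishing $o_\mu\in\mu^2/D+\Z$, and these orders are distinct. The $(i,\mu)$ entry has order $N^io_\mu$ modulo $\ell$. By the rearrangement inequality, exactly one term in the expansion of $Q_0\bmod\ell$ has least order.

Finally, for $\gamma=\left(\begin{smallmatrix}a&b\\ *&d\end{smallmatrix}\right)\in\Gamma_0(D)$, Hecke's transformation formula reads
$$
\theta_\mu|_1\gamma=\chi(d)\,e^{2\pi iab\mu^2/D}\,\theta_{\pm a\mu}.
$$
Since $N\equiv1\pmod D$, the same formula holds for every $\theta_\mu(N^i\tau)$ when $\gamma\in\Gamma_0(L)$. Thus $\gamma$ multiplies the column $\mu=0$ by $\chi(d)$, and permutes the other columns up to $2D$-th roots of unity. Hence $Q=Q_0^{2D}$ has trivial character, and $P_0Q_0^{2D-1}$ has character $\chi$ and weight one more than $Q$. This proves the assertion with $\varphi_0$ in place of $z(f)$.

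By Lemma \ref{euler} we have $Z(Dn)=Z(n)+\Theta(n)\fP_D$. Therefore
$$
z(f)-\varphi_0=\sum_{N\nmid n}z\bigl(\Theta(n)(1-\eps\fP_D)\bigr)q^n .
$$
This is a combination of the theta series of the ideal classes of $K$, with the coefficients of index divisible by $N$ removed. Those series lie in $M_1(\Gamma_0(DN^2),\chi)$ and have integral coefficients, so the lemma follows.
\end{proof}

The poles of $P/Q$ can be removed using the Euler product. Let $L'$ be the prime-to-$\ell$ part of $L$. For a prime $r\nmid\ell L$, write $S_r=r^{w-1}\langle r\rangle$ on forms of weight $w$.

\begin{Proposition}\label{classical}
There is a weight $w>k$ with the following property. For every additive $z:B\to\Z/\ell^k$, the series $z(f)$ is the $q$-expansion of an element of $M_w(\Gamma_1(L');\Z_\ell)/\ell^k$ on which each $S_r$ acts by $\chi(r)$. If $\ell\neq D$, the same holds for $z(f)(q^\ell)$.
\end{Proposition}

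\begin{proof}
Let $X^{\rm ord}$ be the ordinary locus of $X_1(L')$ over $\Z/\ell^k$, cusps included. Let $\mathrm{Ig}\to X^{\rm ord}$ be the Igusa cover, which classifies generalized elliptic curves with an embedding $\xi$ of $\mu_{L'\ell^k}$. We use the following standard facts \cite{Ka}, \cite[\S\S9.3, 12.3]{DI}. The cover is \'etale with group $(\Z/\ell^k)^\times$, it trivializes $\omega$, and its special fibre is geometrically irreducible. A classical form on $\Gamma_1(L'\ell^k)$ with integral $q$-expansion defines a function on $\mathrm{Ig}$ with the same $q$-expansion modulo $\ell^k$.

By Lemma \ref{mero}, $\varphi=P/Q$ is a rational function on $\mathrm{Ig}$ with $q$-expansion $z(f)$. Choose a prime $r\equiv1\pmod{L'\ell^k}$ that splits completely in $H$. Then $a(r)=2$. By Lemma \ref{euler} and the irreducibility of $\mathrm{Ig}$,
\begin{equation}\label{eigen}
T_r\varphi=2\varphi,\qquad\text{where}\quad(T_r\varphi)(E,\xi)=r^{-1}\sum_{|C|=r}\varphi(E/C,\xi).
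\end{equation}

We claim that $\varphi$ has no poles. Since $r\equiv1\pmod{L'\ell^k}$, the operator $T_r$ acts on the expansion at every cusp by $b(n)\mapsto b(rn)+b(n/r)$. It would multiply the order of a pole at a cusp by $r$, which \eqref{eigen} forbids.

Suppose that there is a pole away from the cusps. Among the finitely many such geometric points, choose $(E,\xi)$ so that the conductor of $\End E$ has the largest $r$-adic valuation. As $E$ is ordinary, there is an $r$-isogeny $(E',\xi')\to(E,\xi)$ with $\End E'$ of index $r$ in $\End E$. The other $r$ quotients of $E'$ by subgroups of order $r$ have endomorphism ring of index $r$ in $\End E'$ \cite[Proposition 23]{Ko}. So exactly one term of $T_r\varphi$ has a pole at $(E',\xi')$, while $\varphi$ has none there. This contradicts \eqref{eigen} and proves the claim.

An element $d$ of the Galois group $(\Z/\ell^k)^\times$ acts on $\varphi$ by $d$ if $\ell\neq D$, and by $\chi(d)d$ if $\ell=D$. In both cases this is $d^w$ for some integer $w$. So $\varphi$ descends to a section of $\omega^w$ on $X^{\rm ord}$, on which $S_r$ acts by $\chi(r)$. Multiply it by a high power of a level one form of positive weight whose $q$-expansion is $1$ modulo $\ell^k$. Such a form vanishes at the supersingular points, so the product extends to $X_1(L')$. It lifts to $\Z_\ell$, because $H^1(X_1(L'),\omega^w)=0$ for $w\geq2$. There are only finitely many $z$, so one weight serves for all.

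If $\ell\neq D$, then $L\ell\mid L'\ell^k$, and the same argument applies to $P(\ell\tau)/Q(\ell\tau)$.
\end{proof}

\section{Galois Representations and the Artin Map}\label{galois}

We keep the notation of Section \ref{prelim}. We write $G_\Q\supset G_K,G_F\supset G_H$ for the absolute Galois groups, and Frobenius elements are arithmetic.

\subsection{The Trace Attached to $f$}
If $\ell\neq D$, put
$$
\tilde B=B[U]/\bigl(U^2-a(\ell)U+\chi(\ell)\bigr),\qquad\tilde f=f-(a(\ell)-U)f(q^\ell).
$$
If $\ell=D$, put $\tilde B=B$, $U=a(D)$ and $\tilde f=f$. In both cases $U$ is a unit, and $U_\ell\tilde f=U\tilde f$ by Lemma~\ref{euler}.

\begin{Proposition}\label{trace}
There is a continuous class function $t:G_\Q\to B$, unramified outside $\ell DN$, such that $t(c)=0$ and $t(\Frob_r)=a(r)$ for all primes $r\nmid\ell DN$. Extend $t$ linearly, and put
$$
\cS=\tilde B[G_\Q]\big/\{x:\ t(xy)=0\text{ for all }y\in G_\Q\}.
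$$
Then the following hold in the algebra $\cS$.
\begin{enumerate}
\item For $g\in G_\Q$, we have $g^2-t(g)g+\chi(g)=0$.
\item Let $G_v$ be a decomposition group at $v\in\{\ell,D\}$. Let $\alpha:G_v\to\tilde B^\times$ be the unramified character sending Frobenius to $U$ if $v=\ell$, and to $a(D)$ if $v=D$. Put $\beta=\chi\alpha^{-1}$. Then $t=\alpha+\beta$ on $G_v$, as functions to $\tilde B$, and
\begin{equation}\label{local}
(g-\beta(g))(g'-\alpha(g'))=0\qquad\text{for }g,g'\in G_v .
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\TT$ be the $\Z_\ell$-algebra of endomorphisms of $M_w(\Gamma_1(L');\Z_\ell)$ generated by the $T_r$ and $S_r$ for $r\nmid\ell L$, by $T_\ell$, and by $U_D$ if $\ell\neq D$. Since $w>k$, we have $T_\ell\equiv U_\ell\pmod{\ell^k}$ on $q$-expansions.

By Proposition \ref{classical}, the series $z(\tilde f)$ is a modular form modulo $\ell^k$ for every additive $z:\tilde B\to\Z/\ell^k$. By Lemma \ref{euler}, the operators $T_r,S_r,T_\ell,U_D$ send it to $z(b\tilde f)$ with $b=a(r),\chi(r),U,a(D)$ respectively. The maps $z$ separate the points of $\tilde B$, and $\tilde f=q+\cdots$. So these values define a ring homomorphism $\TT\to\tilde B$. It factors through the largest direct factor $\TT'$ of $\TT$ in which $T_\ell$ is a unit.

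Each local factor of $\TT'\otimes\bar\Q_\ell$ belongs to a newform or an Eisenstein series. Their Galois representations give an odd representation $\rho:G_\Q\to\mathrm{GL}_2(\TT'\otimes\bar\Q_\ell)$, unramified outside $\ell L$, with $\tr\rho(\Frob_r)=T_r$ and $\det\rho(\Frob_r)=S_r$. By Chebotarev's theorem its trace and determinant lie in $\TT'$. Their images in $\tilde B$ are the required $B$-valued function $t$ and the character $\chi$. Any element of $\TT'[G_\Q]$ killed by $\rho$ maps to zero in $\cS$, so the Cayley--Hamilton theorem gives (1).

For (2), it suffices to check the corresponding identities for $\rho$ on each local factor. They hold whenever $\rho|_{G_v}$ has $\alpha$ as a quotient. At $v=\ell$, there is an unramified quotient on which Frobenius acts by the unit root of $X^2-T_\ell X+\ell^{w-1}\langle\ell\rangle$ \cite[Theorem 2]{Wi}. This root lies in $\TT'$ and maps to $U$.

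Let $v=D\neq\ell$, so that $D$ divides $L'$ exactly once. If the form is new at $D$, there is an unramified quotient on which Frobenius acts by $U_D$ \cite{Ca}. For Eisenstein series, this statement and the previous one are immediate. If the form is old at $D$, then $\rho$ is unramified at $D$ and $U_D$ is a root of the characteristic polynomial of Frobenius. The identities then follow from the Cayley--Hamilton theorem.
\end{proof}

By Lemma \ref{euler} and Chebotarev's theorem,
\begin{equation}\label{tvalues}
t(g)=(g|_H)^{1/2}+(g|_H)^{-1/2}\quad\text{for }g\in G_K,\qquad t(g)\in\eps\,\cC/\ell^k\cC\quad\text{for }g\notin G_K .
\end{equation}

\begin{Lemma}\label{unram}
Every inertia subgroup of $G_K$ maps to $1$ in $\cS$. Moreover, $t(\Frob_p)=\eps\fP_p$ for every inert prime $p$.
\end{Lemma}

\begin{proof}
Let $u\in G_K$ lie in an inertia group over $v$. We must show that $t((u-1)y)=0$ for all $y\in G_\Q$. This is known if $v\nmid\ell DN$. The function $t$ is determined by its values at almost all Frobenius elements, so it does not depend on $N$. Choosing another $N$ settles $v=N$.

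Let $v=\ell\neq D$, and let $g\in G_v$ be a Frobenius element. By \eqref{local} we have $(u-1)(g-U)=0$, so
$$
t(y(u-1)g)=U\,t(y(u-1)).
$$
Both values of $t$ lie in $B$, and $1,U$ is a basis of $\tilde B$ over $B$. Hence $t(y(u-1))=0$. Also $t(g)=U+\chi(\ell)U^{-1}=a(\ell)$, which proves the second assertion.

Let $v=D$, and choose $\iota\notin G_K$ in the same inertia group as $u$. Since $H/K$ is unramified, $u\in G_H$. So \eqref{tvalues} gives $t((u-1)y)=0$ for $y\in G_K$. By \eqref{local} we have $(u-1)\iota=u-1$, so the same holds for $y\in\iota G_K$.
\end{proof}

\subsection{Inverting the Artin Map}

\begin{Proposition}\label{inverse}
There is a homomorphism $\kappa:\Cl(F)\to\cC/\ell^k\cC$ that sends the class of every $\fb\in\cI_F$ to the image of $\fb$.
\end{Proposition}

\begin{proof}
Let $J\subset\cS$ be the ideal generated by $\eps\cC$, so that $J^2=0$. By Proposition \ref{trace}(1) and \eqref{tvalues}, every $g\notin G_K$ satisfies
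\begin{equation}\label{square}
g^2-1=t(g)g\in J .
\end{equation}
Therefore conjugation by $c$ inverts every element of the image of $G_K$ in $(\cS/J)^\times$, and this image is abelian. It is finite because $t$ is continuous, and it is unramified by Lemma \ref{unram}. As $H$ is the Hilbert class field of $K$, the group $G_H$ maps into $1+J$. Thus $u\mapsto u-1$ is a homomorphism $G_H\to J$.

We have $G_F=G_H\rtimes\langle c\rangle$. Define $\kappa:G_F\to\cC/\ell^k\cC$ by
$$
\eps\kappa(u)=\eps\kappa(uc)=t(uc)=t((u-1)c)\qquad(u\in G_H).
$$
This is additive on $G_H$, and $\kappa(cuc)=\kappa(u)$. So $\kappa$ is a continuous homomorphism on $G_F$, and $\eps\kappa(g)=t(g)$ for $g\in G_F\setminus G_H$.

The function $t$ vanishes on complex conjugations. By Proposition \ref{trace}(2), it also vanishes on the inertia elements over $D$ that lie outside $G_K$. Together with Lemma \ref{unram}, this shows that $\kappa$ is unramified at all finite and infinite places of $F$. By class field theory, it is a homomorphism on $\Cl(F)$. It remains to evaluate it at a prime $\fp$ of $F$ over a non-split $p$.

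Fix a decomposition group $G_p\subset G_\Q$ over $\fP_p$. Its image in $\Gal(H/\Q)$ is $\langle c\rangle$. We claim that a Frobenius element $\gamma\in G_p\cap G_H$ of $\fP_p$ satisfies
\begin{equation}\label{key}
t((\gamma-1)y)=\eps\fP_p\cdot t(cy)\qquad\text{for }y\notin G_K .
\end{equation}
If $p$ is inert, we may take $\gamma=g^2$, where $g\in G_p$ is a Frobenius element of $p$. Then \eqref{square} and Lemma~\ref{unram} give $\gamma-1=\eps\fP_p\,g$. Since $t(gy)=t(cy)$ by \eqref{tvalues}, the claim follows.

If $p=D$, choose $\iota\notin G_K$ in the inertia subgroup of $G_p$, and write $y=\iota y'$. Here $\beta(\gamma)=a(D)^{-1}=1-\eps\fP_D$. So \eqref{local} gives
$$
(\gamma-1)\iota=(\gamma-1)-\eps\fP_D(\iota-1).
$$
Multiply by $y'$ and apply $t$. By \eqref{tvalues} we have $t((\gamma-1)y')=0$, $\eps\fP_D\,t(\iota y')=0$ and $t(y')=t(cy)$. This proves \eqref{key}.

Now let $\fp$ lie below $\sigma\fP_p$, and lift $\sigma$ to $G_K$. If $\sigma=1$ and $p$ is inert, then $\fp=\fP_p$ in $\cI^+$. Its Frobenius element is $g$, and $\kappa(g)=\fP_p$ by Lemma \ref{unram}. In all other cases $\fp$ is split or ramified in $H$, so $\fp=(\sigma+\sigma^{-1})\fP_p$ in $\cI^+$. Its Frobenius element is $\sigma\gamma\sigma^{-1}$, and \eqref{key} and \eqref{tvalues} give
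$$
\eps\kappa(\sigma\gamma\sigma^{-1})=t\bigl((\gamma-1)\sigma^{-1}c\sigma\bigr)=\eps\fP_p\cdot t(\sigma^2)=\eps(\sigma+\sigma^{-1})\fP_p .\qedhere
$$
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollaries \ref{cor1}, \ref{cor2} and \ref{cor3}}\label{pfmain}

\subsection{Proof of Theorem \ref{main}}
We first check that $\Cl(F)\to\Cl(H)$ is injective. Let $\Sigma\subset G$ contain one element of each pair $\{\sigma,\sigma^{-1}\}$ with $\sigma\neq1$. For a divisor $\fb$ of $F$,
$$
\fb=\sum_{\sigma\in G}\sigma\fb-(1+c)\sum_{\sigma\in\Sigma}\sigma\fb .
$$
The first sum is the divisor of a rational number. If $\fb$ is principal in $H$, the second term is the divisor of a norm from $H$ to $F$. So $\fb$ is principal in $F$.

By Theorem \ref{formula}, every element of $\cR$ is principal in $H$. Hence every element of $\cR\cap\cI_F$ is principal in $F$.

Conversely, let $\fb\in\cI_F$ be principal. By Proposition \ref{inverse}, its image in $\cC$ lies in $\ell^k\cC$ for every prime power $\ell^k$. Since $\cC$ is finitely generated, this image is zero. Thus $\fb\in\cR$.

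Finally, $H/F$ is ramified, so it is linearly disjoint from the Hilbert class field of $F$. By Chebotarev's theorem, every ideal class of $F$ contains a prime of degree one that is inert in $H$. Such a prime lies over a rational prime inert in $K$, and so is supersingular. \qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
The set of Gross--Zagier numbers is stable under $G$. So every element of $\cR$ is the divisor of a product of such numbers and their inverses. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The kernel and cokernel are $\Gal(H/\Q)$-modules. By the two assertions of Theorem \ref{main}, both are killed by $1+c$. The conjugates of $c$ therefore act by $-1$, and $G$ acts trivially. Hence multiplication by $h$ agrees on both with the norm from $H$ to $K$.

The norm of a principal divisor in $\cI$ is the divisor of a power of $\sqrt{-D}$ times a rational number composed of inert primes. By Theorem \ref{main} it lies in $\cR+\Z\dv\sqrt{-D}$, so $h$ kills the kernel. The norm of an ideal class comes from $\Cl(K)$, so $h^2$ kills the cokernel.
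\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
By Linnik's theorem with exponent $5$ \cite{Xy}, we may take $N_0\leq CD^5$ in Lemma \ref{fg}. Every $\fb\in\cI_F$ is then equivalent in $H$ to a divisor $\fb'\in\cI^+$ supported over primes $p\leq CD^6$. Adding $\dv\sqrt{-D}$ if necessary, we may assume that $\fb'\in\cI_F$. Since $\Cl(F)\to\Cl(H)$ is injective, $\fb$ and $\fb'$ are equivalent in $F$.
\end{proof}

\end{document}
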